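\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand\R{{\mathbb R}}
\newcommand\E{{\mathbb E}}
\newcommand\F{{\mathbb F}}
\newcommand\G{{\mathcal G}}
\newcommand\cV{{\mathcal V}}
\newcommand\cU{{\mathcal U}}
\newcommand\cW{{\mathcal W}}
\newcommand\cI{{\mathcal I}}
\newcommand\cR{{\mathcal R}}
\newcommand\cL{{\mathcal L}}
\newcommand\cN{{\mathcal N}}
\newcommand\cB{{\mathcal B}}
\newcommand\cE{{\mathcal E}}
\newcommand\sM{{\mathsf M}}
\newcommand\Tr{{\rm Tr}\,}
\newcommand\Var{{\rm Var}}
\newcommand\re{{\rm Re}\,}
\newcommand\im{{\rm Im}\,}
\newcommand\Pen{{\rm Pen}}
\newcommand\av[1]{[\![#1]\!]}
\newtheorem{thm}{THEOREM}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{COROLLARY}
\newtheorem{mydef}{DEFINITION}

\begin{document}
\title{\bf Free Energies of Dilute Bose Gases:\\ the Lee--Yang term and the logarithmic term}
\author{Claude}
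\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the free energy per volume of a dilute Bose gas, at density $\rho$ and temperature $T\sim\rho^{2/3}$, two orders beyond the formula of Seiringer and Yin. With $a$ the scattering length and $\rho_0=[\rho-\rho_c]_+$ the condensate density of the ideal gas, we prove in the thermodynamic limit that
$$
f=f_0+4\pi a(2\rho^2-\rho_0^2)-\tfrac{16\sqrt\pi}{3}\,T(a\rho_0)^{3/2}+\tfrac43\,a^2T^2\rho_0\ln(a^3\rho)
$$
up to an error $O(a^2\rho^{7/3}|\ln(a^3\rho)|^{1/2})$. Both the upper and the lower bound hold for every non-negative radial potential of finite range, hard spheres included, and uniformly across the critical temperature.
\end{abstract}

\section{Introduction}
At low density the thermodynamics of a Bose gas is expected to depend on the interaction only through the scattering length $a$, for several orders of the expansion. For the ground state energy the leading term is due to Dyson \cite{D} and Lieb--Yngvason \cite{LY}, and the Lee--Huang--Yang term was established in \cite{YY,FS,BBCOS}. Wu \cite{Wu} predicted a logarithm at the next order, which was obtained as an upper bound in \cite{BOSS}. The free energy at the low temperatures $T\sim a\rho$ is treated in \cite{HHNST,HHST,F6}, and a proof of condensation at sufficiently low positive temperature appeared in \cite{OAI}.

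Less is known when $T$ is comparable to the critical temperature, so that a positive fraction of the particles is thermally excited. Seiringer \cite{S} (lower bound) and Yin \cite{Y} (upper bound, see also \cite{BBCD}) proved
\begin{equation}\label{SY}
f(\rho,T)=f_0(\rho,T)+4\pi a(2\rho^2-\rho_0^2)+o(a\rho^2),\qquad \rho_0=[\rho-\rho_c]_+ .
\end{equation}
Here $f_0$ and $\rho_c$ are the free energy and the critical density of the ideal gas. The next term, $-\frac{16\sqrt\pi}3T(a\rho_0)^{3/2}$, goes back to Lee and Yang \cite{LeeYang}. The work closest to ours is that of Brooks, Oldenburg and Saint Aubin \cite{BOS}. They obtain this term as an upper bound for integrable potentials, with an error $\rho^{7/3-h}$, $h>0$. They also remark that the following term is believed to be proportional to $\rho^{7/3}\ln(a^3\rho)$.

In this paper we prove the Lee--Yang term from both sides, allowing hard cores, and we establish the logarithmic term with its coefficient. The coefficient of $a^2\rho^{7/3}$ itself is not determined.

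The reason for the two terms is easy to describe. Set $T=1$ and $g=8\pi a$. The long waves of the gas behave like a classical field $\phi$ with energy $\int|\nabla\phi|^2+\frac g2(|\phi|^2-\rho_0)^2$. Write $\phi=\sqrt{\rho_0}+\eta$. The part quadratic in $\eta$ gives the Lee--Yang term. The cubic part $g\sqrt{\rho_0}\,(\eta+\bar\eta)|\eta|^2$ contributes, in second order,
\begin{equation}
-2g^2\rho_0\int_{1<|x|<g^{-1/2}}\frac{dx}{(4\pi|x|)^3}\approx-4a^2\rho_0|\ln a| .
\end{equation}
The integral runs from the thermal wavelength to the healing length. This picture is standard in physics \cite{BBHLV}, and the same integral is responsible for the logarithm in the critical temperature computed by Arnold, Moore and Tom\'a\v sik \cite{AMT}. Classical fields have been derived rigorously from Bose gases with scaled potentials in a fixed volume \cite{LNR,FKSS,NZZ}. Here we need a fixed potential and an infinite volume.

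The proof has two parts. In the first we compare the gas with a classical field, using Ginibre's loop representation \cite{Gin}. We condition on a coarse version of the loops. The collisions then become rare events with finite range dependence, which we control by Suen's inequality and the Lov\'asz local lemma. To first order this produces an interaction between the steps of the loops, of the type proposed by Betz and Ueltschi \cite{BU}. In the second part we evaluate the classical free energy by the variational method of Barashkov and Gubinelli \cite{BG}, applied around a Bogoliubov measure whose condensate varies in space. We neither assume nor prove long range order.

\section{Model and Main results}
\subsection{Hamiltonian and Notations}
Let $\Lambda$ be the three-dimensional torus of side $L$. On the symmetric functions in $L^2(\Lambda^N)$ we consider
\begin{equation}
H_N=-\sum_{i=1}^N\Delta_i+\sum_{i<j}V(x_i-x_j).
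\end{equation}
The potential $V:\R^3\to[0,\infty]$ is measurable and radial, and vanishes for $|x|>R_0$. If $V$ is unbounded, $H_N$ is the monotone limit of the operators with potentials $\min(V,n)$. We write $B(x,t)$ for a ball, $\|\cdot\|$ for the $L^2$ norm or the operator norm, and $\langle x\rangle=1+|x|$. The relative entropy is denoted by $S(\cdot\|\cdot)$.

\subsection{Free energy}
With $\beta=1/T$, the free energy per volume and the pressure are
$$
f(\rho,T)=-\lim_{L\to\infty,\ N/|\Lambda|\to\rho}\frac{\ln\Tr e^{-\beta H_N}}{\beta|\Lambda|},\qquad
p(\mu)=\lim_{L\to\infty}\frac{\ln \Xi(\mu)}{\beta|\Lambda|},
$$
where $\Xi(\mu)=\sum_N\Tr e^{-\beta(H_N-\mu N)}$. We use the standard facts \cite{Rue,Rob} that these limits exist and that
\begin{equation}\label{Leg}
f(\rho,T)=\sup_\mu\,\{\mu\rho-p(\mu)\}.
\end{equation}

\subsection{Ideal Bose gas in the Thermodynamic Limit}
For $V=0$ and $\mu=-m^2$, the pressure and the density are
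$$
p_0(m)=-T\int\ln\big(1-e^{-\beta(k^2+m^2)}\big)\frac{dk}{(2\pi)^3},\qquad
\varrho(m)=\int\frac{1}{e^{\beta(k^2+m^2)}-1}\frac{dk}{(2\pi)^3}.
$$
Thus $f_0=\sup_{m\ge0}\{-m^2\rho-p_0(m)\}$ and $\rho_c=\varrho(0)$. We put $\rho_0=[\rho-\rho_c]_+$.

\subsection{Scattering length}
For bounded $V$, let $1-w$ solve $(-2\Delta+V)(1-w)=0$ with $w\to0$ at infinity, and put $V_{\rm eff}=V(1-w)\geq0$. Then
\begin{equation}\label{scat}
8\pi a=\int V_{\rm eff},\qquad w=V_{\rm eff}*\frac1{8\pi|x|},\qquad 0\le w(x)\le\min\{1,a/|x|\}.
\end{equation}
For general $V$, the scattering length is the increasing limit of those of $\min(V,n)$. We assume $a>0$.

\subsection{Main results}
\begin{thm}\label{main}
Let $M\ge1$. There are constants $C,\varepsilon>0$, depending only on $M$ and $R_0/a$, with the following property. If $a^3\rho\le\varepsilon$ and $M^{-1}\le\beta\rho^{2/3}\le M$, then
\begin{equation}\label{maineq}
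f=f_0+4\pi a(2\rho^2-\rho_0^2)-\frac{16\sqrt\pi}3T(a\rho_0)^{3/2}+\frac43a^2T^2\rho_0\ln(a^3\rho)+{\rm Err},
\end{equation}
where $|{\rm Err}|\le Ca^2\rho^{7/3}|\ln(a^3\rho)|^{1/2}$.
\end{thm}

Let $f_{\rm LY}$ be the sum of the first three terms on the right side of \eqref{maineq}.
\begin{cor}
If $\rho\to0$ and $\rho_c/\rho\to R\in(0,\infty)$, then
$$
\lim\frac{f-f_{\rm LY}}{a^2T^2\rho\,\ln(a^3\rho)}=\frac43\,[1-R]_+ .
$$
\end{cor}

\section{Basic strategy}
\subsection{Reduction to the Pressure}
We measure lengths in units of $\sqrt\beta$. Then $\beta=1$, $\rho$ stays in a compact subset of $(0,\infty)$, $a$ is the small parameter and $R_0\le Ca$. We put
\begin{equation}
g=8\pi a,\qquad \ell=|\ln a|,\qquad b=a^{-\delta}.
\end{equation}
Here $\delta>0$ is a small absolute constant. All exponents in expressions $b^C$ are absolute, and $\delta$ is chosen so that $b^C\le a^{-1/100}$ for each of them. We write $A\lesssim B$ for $A\le CB$, and $O(a^\infty)$ for a quantity which is $O(a^n)$ for every $n$. The side $L$ is an integer and tends to infinity at fixed $a$. Terms which are $o(|\Lambda|)$ in this limit are omitted.

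Fix a large constant $M_1$. We call $(m,r)$ \emph{admissible} if either $r=0$ and $a\le m\le M_1$, or $m=a$ and $0\le r\le M_1$. For such a pair we write $\varrho=\varrho(m)$ and define
\begin{gather}
\lambda=g(r+2\varrho),\qquad \mu=\lambda-m^2,\qquad E_1=g\big(\tfrac12r^2+r\varrho+\varrho^2\big),\\
E_2(r)=\frac{(2gr)^{3/2}}{12\pi}+\frac{g^2r\,\ell}{16\pi^2}.
\end{gather}

\begin{thm}\label{pressure}
Uniformly in admissible $(m,r)$,
$$p(\mu)=p_0(m)+E_1+E_2(r)+O(a^2\sqrt\ell\,).$$
\end{thm}

\subsection{Proof of Theorem \ref{main}}
Let $A(m)=-m^2\rho-p_0(m)\le f_0$ and $x=\rho-\varrho(m)$. By Theorem \ref{pressure}, $\mu\rho-p(\mu)$ equals
$$
G(m,r)=A(m)+g\big[\rho^2-\tfrac12x^2-\tfrac12(r-x)^2\big]-E_2(r)
$$
up to $O(a^2\sqrt\ell)$. The explicit terms in \eqref{maineq} add up to $G_*+O(a^2)$, where $G_*=f_0+g(\rho^2-\frac12\rho_0^2)-E_2(\rho_0)$. Note that $\rho_c-\varrho(a)=O(a)$.

If $\rho\ge\varrho(a)$, choose $m=a$ and $r=x$. Otherwise choose $r=0$ and $m$ with $x=0$. In both cases $G=G_*+O(a^2)$.

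For every admissible pair we have $x^2\ge\rho_0^2$ and $(r-x)^2\ge(r-\rho_0)^2-Ca$. Since $E_2$ has Lipschitz constant $O(g^{3/2})$,
$$
G(m,r)\le G_*+(A(m)-f_0)-\tfrac g4(r-\rho_0)^2+Ca^2 .
$$
The admissible values of $\mu$ form an interval, whose end points correspond to $m=M_1$ and to $r=M_1$. If $M_1$ is large, then $G\le G_*-g$ at both end points. By concavity the supremum in \eqref{Leg} is attained inside the interval, so it equals $G_*+O(a^2\sqrt\ell)$. \qed

\subsection{Outline of the Proof of Theorem \ref{pressure}: Reduction to a Classical Field}
Let $\gamma=(e^{-\Delta+m^2}-1)^{-1}$ on $\Lambda$, with kernel $\gamma(x-y)$. From now on $\varrho$ stands for $\gamma(0)$. This changes $\mu$ by $o(1)$, which is harmless because convex functions converge locally uniformly. Let $\Xi_0$ be the ideal partition function at chemical potential $-m^2$, and set
$$
\mathcal F=-\ln\big(\Xi(\mu)/\Xi_0\big)+E_1|\Lambda| .
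$$
Let $\nu_0$ be the law of the centered complex Gaussian field with $\E\,\phi(x)\bar\phi(y)=\gamma(x-y)$ and $\E\,\phi(x)\phi(y)=0$. We define the classical potential and a bounded version of it:
\begin{align}
\cV(\phi)&=\tfrac g2|\phi|^4-\lambda|\phi|^2+E_1=\tfrac g2\big(|\phi|^2-r-2\varrho\big)^2-g(r\varrho+\varrho^2),\label{defV}\\
v(\phi)&=\min\{\cV(\phi),gb^6\}-C_1a^2\min\{|\phi|,2b^2\}^{14}.
\end{align}
The first two lemmas compare the gas with the field.

\begin{lem}\label{L1}
If the constant $C_1$ is large enough, then
$$\mathcal F\ge\inf_\nu\Big\{(1-\sqrt a)S(\nu\|\nu_0)+\E_\nu\int v(\phi)\Big\}-Ca^2|\Lambda| .$$
\end{lem}

\begin{lem}\label{L2}
If $\sup_x\E_\nu|\phi(x)|^n\le C_n$ for all $n$, with $C_n$ independent of $a$ and $L$, then
$$\mathcal F\le S(\nu\|\nu_0)+\E_\nu\int\cV(\phi)+Ca^2\sqrt\ell\,|\Lambda| .$$
\end{lem}

The other two evaluate the classical problem.

\begin{lem}\label{L3}
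For each fixed $C_1$, the infimum in Lemma \ref{L1} is at least $-(E_2(r)+Ca^2\sqrt\ell\,)|\Lambda|$.
\end{lem}

\begin{lem}\label{L4}
There is a $\nu$ as in Lemma \ref{L2} with $S(\nu\|\nu_0)+\E_\nu\int\cV\le-(E_2(r)-Ca^2)|\Lambda|$.
\end{lem}

\noindent{\it Proof of Theorem \ref{pressure}.} The four lemmas give $\mathcal F/|\Lambda|=-E_2(r)+O(a^2\sqrt\ell)$. \qed

\medskip
Sections \ref{secpaths} and \ref{seccoll} set up the loops and estimate their collisions. Lemmas \ref{L1} and \ref{L2} are proved in Sections \ref{secL1} and \ref{secL2}. Section \ref{secBog} contains the Gaussian estimates for Lemmas \ref{L3} and \ref{L4}, which are proved in Sections \ref{secL3} and \ref{secL4}. The probabilistic results that we quote are stated in the Appendix as (A1)--(A4).

\section{Definition of the coarse paths}\label{secpaths}
Let $P$ be the Poisson process of Brownian loops of the ideal gas at chemical potential $-m^2$ \cite{Gin}. A loop of integer length $n$ consists of $n$ \emph{steps} $\omega_i:[0,1]\to\Lambda$, and $i+1$ denotes the step which follows $i$. Let $N$ be the number of steps and $X_s=\{\omega_i(s)\}_i$. The Feynman--Kac formula reads
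$$
\Xi(\mu)/\Xi_0=\E\,e^{\lambda N-U},\qquad U=\sum_{i<j}\int_0^1V(\omega_i-\omega_j)\,ds .
$$
The ideal Gibbs state is the mixture of coherent states $\Gamma_0=\int|\phi\rangle\langle\phi|\,\nu_0(d\phi)$. Hence each $X_s$ has the law of a Poisson process with the random intensity $|\phi|^2$, $\phi\sim\nu_0$ \cite{Mac}.

We write $\F(A)=-\ln\E e^{-A}$ and $\F(A|\G)=-\ln\E[e^{-A}|\G]$. For a probability measure $Q$, let $S_\G(Q)$ be the relative entropy of $Q$ with respect to $P$ on the $\sigma$-algebra $\G$. The Gibbs variational principle and the chain rule give
\begin{equation}\label{gibbs}
S(Q\|P)+\E_QA\ \ge\ S_\G(Q)+\E_Q\F(A|\G)\ \ge\ \F(A),
\end{equation}
with equalities if $Q\propto e^{-A}P$.

\begin{mydef}{Coarse paths}\rm

Lift a loop to $\R^3$ and let $x_i=\omega_i(0)$. Given the length and the winding, the center of the loop is uniform and the density of the $x_i$ is proportional to $\exp(-\frac14\sum|x_{i+1}-x_i|^2)$. Every non-constant Fourier mode of this Gaussian chain has variance at least $\frac12$. We can therefore write $x_i=y_i+\epsilon_i$, where the $\epsilon_i$ are independent Gaussians of variance $\frac14$ per coordinate, independent of the $y_i$. Let $\G$ be generated by the $y_i$ and the loop structure. Put
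$$y_i(s)=(1-s)y_i+sy_{i+1},\qquad J_i=|y_{i+1}-y_i| .$$
\end{mydef}

Conditionally on $\G$ we have, with independent Brownian bridges $B_i$,
\begin{equation}\label{decomp}
\omega_i(s)=y_i(s)+(1-s)\epsilon_i+s\epsilon_{i+1}+B_i(s).
\end{equation}

\begin{mydef}{Long, crowded, regular and wild steps}\rm

A step is \emph{long} if $J_i>b$. Divide the other steps into classes, according to the unit cubes which contain $y_i$ and $y_{i+1}$. Such a step is \emph{crowded} if its class has at least $b^{21}$ members, and \emph{regular} otherwise. These three notions are $\G$-measurable. Any step is called \emph{wild} if $\sup_s|\omega_i(s)-y_i(s)|>b$. The corresponding numbers are $N_{\rm long}$, $N_{\rm cr}$ and $N_{\rm wild}$. We denote by $X_s'\subset X_s$ the positions of the regular steps which are not wild.
\end{mydef}

At most $b^C$ regular coarse paths meet a given unit cube. We measure their density by
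$$
n_i(s)=\sum_{j\ {\rm regular}}\langle y_i(s)-y_j(s)\rangle^{-4},\qquad \cR(s)=\sum_{i\ {\rm regular}}n_i(s)^6,\qquad\cR=\int_0^1\cR(s)\,ds .
$$
Then $1\le n_i(s)\le b^C$ for regular $i$. For a configuration $X$, let $R(X)=\int|X\cap B(x,1)|^7dx$. We claim
\begin{equation}\label{transfer}
\E[R(X'_s)|\G]\ge c\,\cR(s).
\end{equation}
Indeed, if a unit cube contains $n$ regular points $y_i(s)$, then $\E[\,|X_s'\cap B(x,1)|\,|\G]\ge cn$ for $x$ in that cube. By Jensen's inequality the left side is at least $c\sum_{\rm cubes}n^7$. By the inequalities of H\"older and Young this sum dominates $c\,\cR(s)$.

\begin{lem}\label{moments}
Let $Q\propto\exp(\lambda N-\int_0^1\cW(X_s)ds)P$, where $\cW$ is translation invariant, superstable, and $\cW(X\cup\{x\})\ge\cW(X)-1$. Then
\begin{equation}\label{mom}
\E_Q\Big[a^2\sum_i(1+J_i^2)+a^{-1}(N_{\rm long}+N_{\rm wild})\Big]\lesssim a^2\big(|\Lambda|+\E_Q\cR+\E_QN_{\rm cr}\big).
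\end{equation}
\end{lem}
\begin{proof}
Delete a step $\omega_i$. Its fugacity and its interaction contribute a factor of at most $e^{\mu+1}$ to the weight. If it was a whole loop, a loop configuration remains. Otherwise a configuration with one open path remains, and the total normalized weight of these is the one-particle density matrix at $(\omega_i(1),\omega_i(0))$ \cite{Gin}. This kernel is positive definite and translation invariant, so it is at most $\E_QN/|\Lambda|$. Integrating the deleted step with the Wiener measure, we get for every $n$
$$\E_Q\sum_i\sup_s|\omega_i(s)-\omega_i(0)|^n\le C_n(|\Lambda|+\E_QN).$$
Given the loops, $\epsilon_i$ has the same law under $Q$ as under $P$. It is Gaussian with mean $\frac18(2x_i-x_{i-1}-x_{i+1})$ and variance at most $\frac14$. The same bound therefore holds for the moments of $J_i$ and of $\sup_s|\omega_i(s)-y_i(s)|$. In particular $\E_Q(N_{\rm long}+N_{\rm wild})=O(a^\infty)(|\Lambda|+\E_QN)$. Now use $N\le\cR+N_{\rm cr}+N_{\rm long}$.
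\end{proof}

\section{Estimates on the Collisions}\label{seccoll}
In this section all probabilities are conditional on $\G$, and only steps which are not long appear. For a pair $e=\{i,j\}$ let $x_e=\omega_i-\omega_j$ and $y_e=y_i-y_j$. We take the nearest periodic image; the other images contribute $O(e^{-cL^2})$. Two different pairs are \emph{adjacent}, $e\sim e'$, if they contain equal or consecutive steps. Let $p_e(s)$ be the density of $x_e(s)$ at the origin. The contact energy of the regular pairs is
$$
\cI(s)=g\sum_{e\ {\rm regular}}p_e(s),\qquad\cI=\int_0^1\cI(s)\,ds .
$$

Put $\tau=s(1-s)$ and $\tau'=s'(1-s')$. By \eqref{decomp}, the covariance matrix of $(\omega_i(s))_i$ is bounded, and it is at least $\frac14(1-2s)^2+2\tau\ge c$. Let $\det$ be the determinant of the covariance of one coordinate of $(x_e(s),x_{e'}(s'))$. Then
\begin{equation}\label{det}
\det\gtrsim\begin{cases}1,&e\ne e',\ s=s',\\ \tau+\tau',&e\neq e',\\ \min\{|s-s'|,\tau+\tau'\},&e=e'.\end{cases}
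\end{equation}
The second bound holds because each of the two pairs contains a bridge which the other does not. The third follows from the conditional variance of a bridge given one of its values. The joint density at $(z,z')$ is at most
\begin{equation}\label{dens}
C\,{\det}^{-3/2}\exp\big(-c|z-y_e(s)|^2-c|z'-y_{e'}(s')|^2\big).
\end{equation}
We will often use $\int_0^1(\tau+\tau')^{-3/2}ds'\lesssim\tau^{-1/2}$ and $\tau^{-1/2}n^2\le\tau^{-3/4}+n^6$.

\subsection{The potential $V$}
Give each pair an independent exponential variable of mean one. Let $A_e$ be the event that $\int_0^1V(x_e)ds$ exceeds it. Then $\E[e^{-U}|\G]$ is the probability that no $A_e$ occurs, and $\sim$ is a dependency graph for these events.

\begin{lem}\label{hard}
For $e=\{i,j\}$ and $e'\ne e$,
\begin{align}
\Big|P(A_e)-g\int_0^1p_e\Big|&\lesssim a^2\int_0^1(\tau^{-1/2}+J_i+J_j)\langle y_e(s)\rangle^{-4}ds,\label{one}\\
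P(A_e\cap A_{e'})&\lesssim a^2\iint(\tau+\tau')^{-3/2}\langle y_e(s)\rangle^{-4}\langle y_{e'}(s')\rangle^{-4}ds\,ds'.\label{two}
\end{align}
Moreover $P(A_e)\lesssim a\int_0^1\langle y_e(s)\rangle^{-4}ds$.
\end{lem}
\begin{proof}
Divide $[0,1]$ into intervals $I$ of a common length in $[a^2,2a^2]$, with midpoints $s_I$. Let $H_{e,I}$ be the event that $|x_e|\le R_0$ somewhere in $I$. Let $Y$ be a non-degenerate Gaussian vector of values of relative paths, one of which is $x_e(s_I)$. Let $|Y|_*$ be the distance of $Y$ from its mean, in the metric of the inverse covariance.

The increments $x_e(s)-x_e(s_I)$, $s\in I$, have mean and standard deviation $O(a)$. Conditioning on $Y$ shifts their mean by $O(a|Y|_*)$ and lowers their covariance. By Anderson's inequality and the Gaussian tail of the Brownian maximum,
\begin{equation}\label{hit}
P(H_{e,I}|Y)\lesssim\exp\big(-c|x_e(s_I)|^2/a^2+|Y|_*^2/8\big).
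\end{equation}
The choice $Y=x_e(s_I)$ gives $P(H_{e,I})\lesssim a^3\langle y_e(s_I)\rangle^{-4}$. Next take $Y=(x_e(s_I),x_{e'}(s_{I'}))$ and the geometric mean of two bounds \eqref{hit}. This gives
$$P(H_{e,I}\cap H_{e',I'})\lesssim a^6{\det}^{-3/2}\langle y_e(s_I)\rangle^{-4}\langle y_{e'}(s_{I'})\rangle^{-4}.$$
Summing over the intervals proves \eqref{two} and the last assertion.

For \eqref{one} we may assume that $V$ is bounded, by monotone convergence. Condition also on the $\epsilon$'s. Then $x_e$ is a Brownian bridge with generator $2\Delta$. Let $t_*$ be the time at which $\int_0^tV(x_e)$ reaches the exponential variable, and let $\mathcal A_t=\int_0^tV_{\rm eff}(x_e)$. Since $t_*$ has rate $V(x_e)$, we have $\E\mathcal A_{t_*\wedge1}=\E[1_{t_*<1}(1-w(x_e(t_*)))]$. The strong Markov property yields
\begin{equation}\label{kill}
\E\mathcal A_1-P(A_e)=\E\big[1_{t_*<1}\,\Psi(1-t_*,x_e(t_*),x_e(1))\big].
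\end{equation}
Here $\Psi(t,z,y)+w(z)$ is the mean of $\mathcal A_t$ for the bridge from $z$ to $y$ in time $t$. The Laplace transform of the heat kernel shows that this mean equals
$$
\int\frac{V_{\rm eff}(z')}{8\pi}\Big(\frac1{|z-z'|}+\frac1{|z'-y|}\Big)\exp\Big(-\frac{(|z-z'|+|z'-y|)^2-|z-y|^2}{8t}\Big)dz' .
$$
With $q=|z-z'|$, the fraction in the exponent lies between $0$ and $q(q+|z-y|)/(2t)$. By \eqref{scat} and $\min\{1/q,q/t\}\le t^{-1/2}$,
$$
|\Psi|\le2,\qquad|\Psi|\lesssim a\big(t^{-1/2}+|z-y|/t+1/|y|\big).
$$

Now we average over the $\epsilon$'s. If $t_*$ lies in the last interval, we use $|\Psi|\le2$. For $t_*$ in another interval $I$ we take $Y=(x_e(s_I),x_e(1))$ and $\tau=\tau(s_I)$. Since $|x_e(t_*)|\le R_0$,
$$
|\Psi|\lesssim a\Big[\tau^{-1/2}\big(1+|x_e(s_I)|/a+|Y|_*\big)+J_i+J_j+|x_e(1)|^{-1}\Big].
$$
The variance of $x_e(1)$ given $x_e(s_I)$ is at least $c\tau$. By \eqref{hit}, the interval $I$ therefore contributes at most $Ca^4(\tau^{-1/2}+J_i+J_j)\langle y_e(s_I)\rangle^{-4}$ to \eqref{kill}. Finally, $V_{\rm eff}$ has integral $g$ and range $O(a)$, so $\E\mathcal A_1=\int_0^1[gp_e+O(a^2)\langle y_e\rangle^{-4}]ds$.
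\end{proof}

\begin{lem}\label{hardF}
Let $U_{\rm reg}$ be the interaction among the regular steps. Then
\begin{align}
\F(U|\G)&\ge\cI+c\,ab^{21}N_{\rm cr}-Ca^2\Big(\cR+\sum_iJ_i^2\Big),\label{Ulow}\\
\F(U_{\rm reg}|\G)&\le\cI+Ca^2\Big(\cR+\sum_iJ_i^2\Big).\label{Uup}
\end{align}
\end{lem}
\begin{proof}
Summing Lemma \ref{hard} over the regular pairs gives
$$
\sum_eP(A_e)=\cI+O\Big(a^2\cR+a^2\sum J_i^2\Big),\qquad
\sum_{e\sim e'}P(A_e\cap A_{e'})\lesssim a^2\cR .
$$
Likewise $\sum P(A_e)P(A_{e'})\lesssim a^2\cR$, where the sum is over equal or adjacent pairs. Also $\sum_{e'\sim e}P(A_{e'})\lesssim ab^C$. Hence (A2) gives \eqref{Uup}.

For \eqref{Ulow}, split each crowded class into groups whose sizes lie between $b^{21}$ and $3b^{21}$. We keep only the regular pairs and the pairs within a group; this lowers $U$. A pair within a group has $|y_e|\le\sqrt3$, so $P(A_e)\ge ca$ by \eqref{one}. These pairs add at least $cab^{21}N_{\rm cr}$ to the first sum above and at most $a^2b^CN_{\rm cr}$ to the second. Now apply (A1).
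\end{proof}

\subsection{A soft potential}
Let $\theta$ be smooth, radial and non-increasing, with $\theta=1$ on $|k|\le1$ and $\theta=0$ on $|k|\ge2$. Let $K$ be a large constant times $\sqrt\ell$. Take the function with Fourier transform $\theta(k/K)$, restrict it to $|x|\le b/2$, and normalize its integral to one. Call the result $\chi$. The last two operations change the function by $O(a^\infty)$ in $L^1$. We put
$$W=g\,\chi*\chi .$$
Then $W$ has range $b$ and $|W(x)|\lesssim aK^3\langle Kx\rangle^{-10}$. For a regular pair we set $W_e(s)=W(x_e(s))$ if neither step is wild, and $W_e(s)=0$ otherwise.

\begin{lem}\label{soft}
With sums over the regular pairs,
\begin{align}
\E\sum W_e(s)&=\cI(s)+O(a^2|\Lambda|),\label{s1}\\
\Var\sum W_e(s)&=\E\sum W_e(s)^2+O(a^2\cR(s)),\label{s2}\\
\Var\int_0^1\sum W_e(s)\,ds&\lesssim a^2K\cR .\label{s3}
\end{align}
\end{lem}
\begin{proof}
The variance of $x_e(s)$ is at least $c$, and $\widehat W=g+O(a^\infty)$ on $|k|\le K$. Thus $\E W_e(s)=gp_e(s)+O(a^{10})$. We use this for the at most $b^C|\Lambda|$ pairs with $|y_e(s)|\le3b$. For the others $W_e(s)=0$ and $p_e\lesssim e^{-c|y_e|^2}$. This proves \eqref{s1}.

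Pairs which are neither equal nor adjacent are independent. We have $\E|W_e(s)|\lesssim a\langle y_e(s)\rangle^{-4}$, and by \eqref{dens}
$$\E|W_e(s)W_{e'}(s')|\lesssim a^2{\det}^{-3/2}\langle y_e(s)\rangle^{-4}\langle y_{e'}(s')\rangle^{-4}.$$
With \eqref{det} this gives \eqref{s2} and the terms $e\ne e'$ in \eqref{s3}. For $e=e'$ we also have the bound $Ca^2K^3\langle y_e(s)\rangle^{-4}$, and $\int\min\{K^3,|s-s'|^{-3/2}\}ds'\lesssim K$.
\end{proof}

\section{Proof of Lemma \ref{L1}}\label{secL1}
We pass from the loops to the field through a bounded local function of one configuration $X$. Let $\sigma(x)=\sum_i\chi(x-X_i)$ and $\lambda'=\lambda+\frac g2\|\chi\|^2$. With a large constant $C_0$, define
\begin{align*}
h_1(x)&=\tfrac g2\sigma(x)^2-\lambda'\sigma(x),\\
h_2(x)&=\frac1{4|B(0,1)|}\sum_{i\ne j}1(|x-X_i|\le1)\,W(X_i-X_j)^2,\\
h_3(x)&=C_0a^2|X\cap B(x,1)|^7 .
\end{align*}
Their integrals are $\sum_{i<j}W-\lambda|X|$, $\frac12\sum_{i<j}W^2$ and $C_0a^2R(X)$. The term $h_2$ will cancel the largest part of a variance, once in each of the next two subsections. Put
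$$
h=\min\{h_1,gb^{17}\}+\min\{h_2,a^{3/2}\}-\min\{h_3,a^{3/2}\},\qquad\cU(X)=\int h .
$$
Since $h_1\ge-CgK^6$, we have $|h|\lesssim gb^{17}$. Moreover $h(x)$ depends only on $X\cap B(x,3b)$.

\subsection{From the loops to $\cU$}
Removing one point changes $\cU$ by $O(gb^{20})$. For $X_s'$ we have $h_3\le a^2b^C\le a^{3/2}$. Hence
$$
\cU(X_s)\le\sum W_e(s)+\tfrac12\sum W_e(s)^2-C_0a^2R(X_s')-\lambda N+Cgb^{20}\big(N_{\rm long}+N_{\rm cr}+N'_{\rm wild}\big),
$$
where $N'_{\rm wild}$ counts the wild regular steps. Given $\G$, the random part of the right side is a local sum in the sense of (A3), and each step is wild with probability $O(a^\infty)$. So only $\sum W_e$ matters for the variance. By (A3), \eqref{s1}, \eqref{s2} and \eqref{transfer},
$$
\F(\cU(X_s)|\G)\le\cI(s)-\lambda N-(cC_0-C)a^2\cR(s)+Cgb^{20}(N_{\rm long}+N_{\rm cr})+Ca^2|\Lambda| .
$$

Integrate over $s$ and compare with \eqref{Ulow}. Then take the expectation in $Q\propto e^{\lambda N-U}P$, to which Lemma \ref{moments} applies. The terms with $N_{\rm cr}$ are dominated by $cab^{21}N_{\rm cr}$, and those with $\cR$ by $cC_0a^2\cR$. With \eqref{gibbs} we obtain
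\begin{align}
\F(U-\lambda N)&\ge\int_0^1\Big\{S_\G(Q)+\E_Q\F(\cU(X_s)|\G)\Big\}ds-Ca^2|\Lambda|\nonumber\\
&\ge\F(\cU(X_0))-Ca^2|\Lambda| .\label{step1}
\end{align}
In the last step we used that the law of $X_s$ does not depend on $s$.

\subsection{From $\cU$ to the field}
Fix $\phi$, and let $X$ be Poisson with intensity $|\phi|^2$. By (A3),
\begin{equation}\label{Fphi}
\F(\cU|\phi)=\E[\cU|\phi]-\tfrac12\Var(\cU|\phi)+O(a^2|\Lambda|).
\end{equation}
Call $x$ \emph{rough} if $\sup_{B(x,3b)}|\phi-\phi(x)|>b$. Call the other points \emph{small} if $|\phi(x)|\le b^2$, and \emph{large} otherwise. Let $n=|\phi|^21(|\phi|\le2b^2)$, and let $\E'$, $\Var'$ refer to the Poisson process with intensity $n$. Near a small point the two processes coincide. Under $\E'$ the three truncations change $h(x)$ by $O(a^\infty)$ in $L^2$, since $B(x,3b)$ contains $O(b^7)$ points on average. For a Poisson process,
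$$
\Var'\Big(\sum_{i<j}W-\lambda|X|\Big)=\tfrac12\iint W^2\,n\,n+\int(W*n-\lambda)^2n .
$$
Consequently
$$
\tfrac12\Var(\cU|\phi)\le\E'\int h_2+Ca^2\int(1+n^3)+a^2b^C\,|\{x\text{ not small}\}| .
$$

For the mean we have $\E'\int h_3\lesssim a^2\int(1+n^7)$, $\E'h_2\le a^2b^C$, and
$$
\E'h_1=\tfrac g2(\chi*n)^2-\lambda\,\chi*n+t,\qquad t=\tfrac g2\big(\chi^2-\|\chi\|^2\chi\big)*n .
$$
Here $\int t=0$ and $|t|\lesssim gK^3b^4$. So we may subtract $t(x)$ from the integrand at every point. We consider the three kinds of points.
\begin{enumerate}
\item At a small point, $\E'h_1-t=\cV(\phi)-E_1+O\big(gb^C\,\big|\chi*|\phi|^2-|\phi|^2\big|\big)$.
\item At a large point, $\sigma(x)$ has mean $(1+O(1/b))|\phi(x)|^2$ and variance $O(K^3|\phi(x)|^2)$. By Chebyshev's inequality $\E[h(x)|\phi]\ge cgb^8$. This exceeds $gb^6$ plus all the errors attached to $x$.
\item At a rough point all terms are $O(gb^C)$.
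\end{enumerate}
Inserting this in \eqref{Fphi}, we get for large $C_1$
\begin{equation}\label{step2}
\F(\cU|\phi)\ge\int v(\phi)-(E_1+Ca^2)|\Lambda|-gb^C\Big(|\{x\text{ rough}\}|+\big\|\chi*|\phi|^2-|\phi|^2\big\|_1\Big).
\end{equation}

\subsection{The remaining errors}
We have $\F(\cU(X_0))=\inf_\nu\{S+\E_\nu\F(\cU|\phi)\}$, with $S=S(\nu\|\nu_0)$. By (A4) we can realize $\nu$ as the law of $\phi_0+Z$, where $\phi_0\sim\nu_0$ and $\E\langle Z,\gamma^{-1}Z\rangle\le S$.

The oscillation of $\phi_0$ on $B(x,3b)$ exceeds $b/2$ with probability $O(a^\infty)$. The form $\langle Z,\gamma^{-1}Z\rangle$ controls $\|\nabla Z\|^2_{H^2}$. By the local Sobolev inequality,
$$\E_\nu|\{x\text{ rough}\}|\le O(a^\infty)|\Lambda|+b^CS .$$
Let $\phi_>$ be the part of $\phi$ with frequencies above $K/2$. Then $\E\|\phi\|^2\lesssim|\Lambda|+a^{-2}S$ and $\E\|\phi_>\|^2\lesssim e^{-K^2/8}(|\Lambda|+S)$. The function $|\phi-\phi_>|^2$ has frequencies at most $K$, so
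$$
\E\big\|\chi*|\phi|^2-|\phi|^2\big\|_1\lesssim\E\|\phi\|\|\phi_>\|+O(a^\infty)\E\|\phi\|^2\lesssim a^{10}(|\Lambda|+S).
$$
The last term of \eqref{step2} thus costs at most $a^2|\Lambda|+\sqrt a\,S$. With \eqref{step1} this proves Lemma \ref{L1}. \qed

\section{Proof of Lemma \ref{L2}}\label{secL2}
We compare with the soft gas whose interaction is
$$
\cW(X)=\sum_{i<j}W(X_i-X_j)+C_0a^2K\,R(X)+\Pen(X),\quad
\Pen(X)=\int\big[\,|X\cap B(x,3b)|-b^5\big]_+^2dx .
$$
Let $\Xi_W$ be its partition function at chemical potential $\mu$, and let $Q$ be its loop measure. If a new point has $k$ points within distance $b$, it increases $\cW$ by at least $[k-b^5]_+-CaK^3k\ge-1$. So Lemma \ref{moments} applies to $Q$. We first show that
\begin{equation}\label{compare}
\ln\Xi(\mu)\ge\ln\Xi_W-Ca^2|\Lambda| .
\end{equation}

\subsection{Steps which do not interact}
A crowded region may be very costly for $V$. We therefore allow each step to be exempted from the interaction, at the price of a factor $a^2$. Call the resulting partition function $\Xi'(\mu)$. Summing over the strings of exempted steps gives, with $B=(1-a^2e^{\mu+\Delta})^{-1}$,
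$$
\Xi'(\mu)=\det B\ \sum_N\Tr\big[B^{\otimes N}e^{\mu N-H_N}\big]\le e^{Ca^2|\Lambda|}\,\Xi(\mu+3a^2).
$$
We use this at $\mu-3a^2$. In $\Xi'$ we keep only the term in which exactly the long and the crowded steps are exempted. By \eqref{gibbs} and \eqref{Uup},
\begin{multline}\label{ghost}
-\ln\frac{\Xi(\mu)}{\Xi_0}\le S_\G(Q)+\E_Q[\cI-\lambda N]+Ca^2|\Lambda|\\
+\E_Q\Big[Ca^2\cR+Ca^2\sum_i(1+J_i^2)+2\ell(N_{\rm long}+N_{\rm cr})\Big].
\end{multline}

\subsection{The soft gas}
Consider a crowded class with $k$ members, at least half of which are not wild. At every time $|X_s\cap B(x,3b)|\ge k/2$ for $x$ in a ball of radius $b$. Since $[\,\cdot-b^5]_+^2$ is superadditive,
\begin{equation}\label{crowd}
N_{\rm cr}\le2N_{\rm wild}+b^{-21}\Pen(X_s).
\end{equation}
Let $k_i=|X_s\cap B(\omega_i(s),b)|$. Then $\sum_ik_i1(k_i>2b^5)\lesssim\Pen(X_s)$. Hence $\sum_{i<j}W$ differs from $\sum W_e(s)$ by at most $CaK^3(b^5|X_s\setminus X_s'|+\Pen(X_s))$. Put
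$$\widetilde U=\int_0^1\Big\{\sum W_e(s)+C_0a^2KR(X_s')\Big\}ds .$$
Using \eqref{crowd}, we find
$$\int_0^1\cW(X_s)\,ds\ge\widetilde U+\tfrac12\int_0^1\Pen(X_s)\,ds-N_{\rm long}-N_{\rm wild}.$$
By (A3), \eqref{s1}, \eqref{s3} and \eqref{transfer},
$$\F(\widetilde U|\G)\ge\cI+(cC_0-C)a^2K\cR-Ca^2|\Lambda| .$$
The first inequality in \eqref{gibbs} now gives
\begin{multline*}
-\ln\frac{\Xi_W}{\Xi_0}\ge S_\G(Q)+\E_Q[\cI-\lambda N]-Ca^2|\Lambda|\\
+\E_Q\Big[(cC_0-C)a^2K\cR+\tfrac12\int_0^1\Pen\,ds-N_{\rm long}-N_{\rm wild}\Big].
\end{multline*}
We compare this with \eqref{ghost}. By \eqref{mom} and \eqref{crowd}, the terms with $\cR$ and $\Pen$ absorb all errors up to $Ca^2|\Lambda|$, if $C_0$ is large. This proves \eqref{compare}.

\subsection{The trial state}
For the soft gas we take the trial state $\Gamma=\int|\phi\rangle\langle\phi|\,\nu(d\phi)$. Monotonicity of the relative entropy gives $S(\Gamma\|\Gamma_0)\le S(\nu\|\nu_0)$. The positions in a coherent state are Poisson with intensity $|\phi|^2$. By the moment assumption, $\Tr\Gamma R\lesssim|\Lambda|$ and $\Tr\Gamma\,\Pen=O(a^\infty)|\Lambda|$. Moreover $\widehat W\le g+O(a^\infty)$. The quantum variational principle yields
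$$
-\ln\frac{\Xi_W}{\Xi_0}\le S(\nu\|\nu_0)+\E_\nu\int\big(\tfrac g2|\phi|^4-\lambda|\phi|^2\big)+Ca^2K|\Lambda| .
$$
With \eqref{compare} this is Lemma \ref{L2}. \qed

\section{Estimates on the Bogoliubov Measure}\label{secBog}
We write $\av F=|\Lambda|^{-1}\E\int F$. We use the healing length $\xi$ and an infrared cutoff $\kappa$:
\begin{equation}
\xi=g^{-1/2},\qquad\kappa=g^{17/25},\qquad\text{so that}\quad\kappa^3\ell\ll g^2 .
\end{equation}

\subsection{Separation of the lowest modes}
For $a\le s\le1$, let $\gamma_s$ have the Fourier multiplier $\widehat\gamma(k)(1-\theta(k/s))$. Then
\begin{equation}\label{kernel}
|\gamma_s(x)|\lesssim\langle x\rangle^{-1}\langle sx\rangle^{-10},\qquad
\gamma_s(x)=\frac1{4\pi|x|}+O(s+|x|^{-2})\quad\text{if }m=a,\ |x|\ge1 .
\end{equation}
The first bound follows from a dyadic decomposition in $k$. For the second, compare $\gamma(x)=\sum_{n\ge1}e^{-a^2n}(4\pi n)^{-3/2}e^{-x^2/4n}$ with the integral over $n$, and use $|\gamma-\gamma_s|\lesssim s$.

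Put $D=\gamma_\kappa$, $d=D(0)$ and $c_\kappa=\varrho-d=O(\kappa)$. Under $\nu_0$, the field is the sum of a field $\psi$ with covariance $\gamma-D$ and an independent field with covariance $D$. We call the law of the latter $\nu_D$. The field $\psi$ has $O(\kappa^3|\Lambda|)$ modes. Let $\cV_D$ be the last expression in \eqref{defV}, with $(r,\varrho)$ replaced by $(\tilde r,d)$, where $\tilde r=r+2c_\kappa$. Then
$$\cV=\cV_D-g\tilde rc_\kappa+gc_\kappa^2 .$$
Since $E_2(\tilde r)=E_2(r)+O(g^2)$, \emph{we write $r$ for $\tilde r$ from now on.} There are two cases.

If $r\le\kappa^2/g$, then $E_2(r)$ and $\cV-\cV_D$ are $O(g^2)$.

If $r>\kappa^2/g$, then $m=a$. In this case we have, with $q(t)=\ln(1+t)-t$,
\begin{equation}\label{LYterm}
\frac{\Tr q(2grD)}{2|\Lambda|}-grc_\kappa=\frac12\int q\Big(\frac{2gr}{k^2}\Big)\frac{dk}{(2\pi)^3}+O(g^2)=-\frac{(2gr)^{3/2}}{12\pi}+O(g^2).
\end{equation}
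Indeed, restoring the low modes inside the logarithm costs $O(\kappa^3\ell)$. Replacing $\widehat\gamma$ by $k^{-2}$ then costs $O(g^2)$, because $|q'(t)|\le\min\{1,t\}$.

\subsection{The measure $\nu_u$}
Let $u:\Lambda\to\mathbb C$ be deterministic, with $|u|^2\le r$ and $|\nabla u|\lesssim\kappa$. Put $\cL(\eta)=2\re\bar u\eta$, and abbreviate $\cL=\cL(\eta)$. The Bogoliubov measure is the Gaussian measure
$$\nu_u(d\eta)\propto e^{-\frac g2\|\cL\|^2}\nu_D(d\eta).$$
The covariance of $\cL$ is $\sM=\bar uDu+uD\bar u$ under $\nu_D$, and $\sM_u=\sM(1+g\sM)^{-1}\le1/g$ under $\nu_u$. For any law $\nu'$,
\begin{equation}\label{entropy}
S(\nu'\|\nu_D)=S(\nu'\|\nu_u)+\tfrac12\Tr q(g\sM)-\tfrac g2\,\E_{\nu'}\int(\cL^2-2|u|^2d).
\end{equation}

From now on $\eta\sim\nu_u$. For a field $F$, let $F_{\rm lo}=\theta(-i\xi\nabla)(F-\E F)$ and $F_{\rm hi}=F-\E F-F_{\rm lo}$. We define
$$
\cN=|\eta|^2-d,\qquad\eta^{(3)}=(|\eta|^2-2d)\eta,\qquad\eta^{(4)}=|\eta|^4-4d|\eta|^2+2d^2,
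$$
$$
F^\circ=g\big(u(\cN-\E\cN)+\cL\eta-\E\cL\eta\big),\qquad F^\bullet=F^\circ-gu\,\cN_{\rm lo}.
$$
The covariance of $\nu_u$ is at most that of $\nu_D$. Hence a Wick monomial of degree $n$ for $\nu_u$ has a covariance operator bounded by a constant times the operator with kernel $D(x-y)^n$. For $n=2$ the multiplier of this operator is $O(1/(|k|+\kappa))$. In particular $\E\cN_{\rm lo}(x)^2\lesssim g$.

\begin{lem}\label{Bog}
Assume $m=a$.
\begin{enumerate}
\item[(a)] $\Tr q(g\sM)\ge\Tr q(2grD)$.
\item[(b)] The covariances between the components of $\eta(x)$ and $\eta(y)$ differ from their values under $\nu_D$ by $O(1/\xi)$.
\item[(c)] $\|\sM_u\delta_x\|^2\lesssim\xi$.
\item[(d)] $\frac13\av{\bar F^\circ\gamma_{1/\xi}F^\circ}\le g^2r\ell/(16\pi^2)+O(g^2)$.
\item[(e)] $\frac13\av{\bar F^\bullet DF^\bullet}\le g^2r\ell/(16\pi^2)+O(g^2\sqrt\ell)$, and $\av{\bar\eta^{(3)}D\eta^{(3)}}\lesssim1$.
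\end{enumerate}
For $u=\sqrt r$, (a) and (d) are equalities.
\end{lem}
\begin{proof}
(a) The function $q$ is concave, so $\Tr q(g\sM)\ge\frac12\Tr q(2g\bar uDu)+\frac12\Tr q(2guD\bar u)$. Both traces equal $\Tr q(2gD^{1/2}|u|^2D^{1/2})$. Now use that $q$ decreases and $|u|^2\le r$.

(b) Under $\nu_u$, the variance of a real linear functional is lowered by $g\langle k,(1+g\sM)^{-1}k\rangle$, where $k$ is its covariance with $\cL$ under $\nu_D$. This non-negative form is at most the variance under $\nu_D$, and also at most $g\|k\|^2$. Split $\eta(x)$ at the frequency $1/\xi$. For the low part the first bound gives $O(1/\xi)$. For the high part the second gives $O(g\xi)=O(1/\xi)$. The Schwarz inequality extends this to $x\ne y$.

(c) Write $\delta_x=\delta_1+\delta_2$ with $\delta_1=\theta(-i\xi\nabla)\delta_x$. Then $\|\sM_u\delta_1\|\le\|\delta_1\|/g\lesssim\xi^{1/2}$. Moreover $\|\sM_u\delta_2\|\le\|\sM\delta_2\|\lesssim\|Du\delta_2\|$, and $u\delta_2=u(x)\delta_2-(u-u(x))\delta_1$. We have $\|D\delta_2\|\lesssim\xi^{1/2}$. The function $(u-u(x))\delta_1$ has $L^1$ norm $O(\kappa\xi)$, so it contributes $O(\kappa^{1/2}\xi)=O(\xi^{1/2})$.

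(d) We have $F^\circ=g(2u\,{:}|\eta|^2{:}+\bar u\,{:}\eta^2{:})$, with Wick ordering for $\nu_u$. By (b), writing $D$ for $D(x-y)$,
$$
\E\bar F^\circ(x)F^\circ(y)=g^2\big[4\bar u(x)u(y)+2u(x)\bar u(y)\big]D^2+g^2O(|D|/\xi+\xi^{-2}).
$$
Multiply by $\gamma_{1/\xi}(x-y)$ and integrate. By \eqref{kernel} the error gives $O(g^2)$. Both $\int\gamma_{1/\xi}D^2$ and $\int|\gamma_{1/\xi}|D^2$ equal $\ln\xi/(16\pi^2)+O(1)$. The bracket has modulus at most $6r$, and $2\ln\xi=\ell+O(1)$.

(e) Since $\|\gamma_{1/\xi}\|\lesssim\xi^2$, the field $gu\cN_{\rm lo}$ contributes $O(g^2)$ to the quadratic form in (d). By the Schwarz inequality, (d) holds for $F^\bullet$ with the error $O(g^2\sqrt\ell)$. The operator $D-\gamma_{1/\xi}\ge0$ has trace $O(|\Lambda|/\xi)$. So it suffices to show that the covariance operator of $F^\bullet/g$ is $O(\xi)$.

For $u\cN_{\rm hi}$ this follows from the multiplier bound above. For centered jointly Gaussian real fields with covariances $C'$ and $C''$, the covariance of their product is at most the operator with kernel $2C'(x,y)C''(x,y)$. For $\cL\eta_{\rm lo}$ the norm of this operator is $\lesssim\|\sM_u\|\sup_x\E|\eta_{\rm lo}(x)|^2\lesssim\xi$. For $\cL\eta_{\rm hi}$ we may replace the covariance of $\eta_{\rm hi}$ by the larger one under $\nu_D$, whose kernel has $L^2$ norm $O(\xi^{1/2})$. Then (c) and the Schur test give $O(\xi)$.

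Finally, by (b), $\eta^{(3)}$ is a Wick monomial of degree three plus a linear term with coefficients $O(1/\xi)$. They contribute $O(\int D^4)$ and $O(g\int D^2)$, and both are $O(1)$.
\end{proof}

\subsection{Expansion of the energy}
Let $\eta_t$ be a Brownian motion with $\eta_1=\eta$. Let $Z_t$ be an adapted drift, and put
$$Z=Z_1,\qquad\cE=|\Lambda|^{-1}\E\int_0^1\langle\dot Z_t,D^{-1}\dot Z_t\rangle\,dt .$$
The cost of this drift in (A4) is $|\Lambda|\cE+\frac g2\E\int_0^1\|\cL(\dot Z_t)\|^2dt$. Since $\widehat D\le k^{-2}1(|k|\ge\kappa)$,
\begin{equation}\label{Zb}
\kappa^2\av{|Z|^2}\le\av{|\nabla Z|^2}\le\cE .
\end{equation}
For any field $\Phi=u+\zeta$, put $Y=|\Phi|^2-r$. Expanding the square gives the pointwise identity
\begin{equation}\label{expand}
\cV_D(\Phi+\eta)-\tfrac g2(\cL^2-2|u|^2d)-g\,\cL\,\cL(Z)=\tfrac g2Y^2+g\sum_{n=1}^6T_n,
\end{equation}
where
\begin{align*}
T_1&=(Y-\cL(Z))\cL,&T_2&=2Y\re\bar\zeta\eta,\\
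T_3&=Y\cN,&T_4&=2\re\bar\zeta(\cL\eta-ud),\\
T_5&=|\zeta|^2\cN+\re\bar\zeta^2\eta^2,&T_6&=2\re\bar\Phi\eta^{(3)}+\tfrac12\eta^{(4)} .
\end{align*}

\section{Proof of Lemma \ref{L3}}\label{secL3}
Dividing by $1-\sqrt a$ replaces $g$ by $g/(1-\sqrt a)$ and changes $C_1$ by a bounded factor. This changes $E_2$ by $O(a^2)$, and below we only use that $g$ and $a$ are comparable. So it suffices to bound $\F(\int v)$ under $\nu_0$. We prove, for each fixed $\psi$,
\begin{equation}\label{goal}
\F\Big(\int v\,\Big|\,\psi\Big)\ge-\big(E_2(r)+Cg^2\sqrt\ell\,\big)|\Lambda|-\tfrac12\|\nabla\psi\|^2 .
\end{equation}
This is enough, since $k^2\widehat\gamma\le1$ gives $\E e^{\|\nabla\psi\|^2/2}\le e^{C\kappa^3|\Lambda|}$.

\subsection{Choice of the condensate}
Let $\Pi_t$ be the projection of $\mathbb C$ on the disc of radius $t$. Let $j_\kappa(x)=\kappa^3j(\kappa x)$, where $j$ is a smooth radial probability density on the unit ball. If $r>\kappa^2/g$ we choose
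$$u=j_\kappa*u_0,\qquad u_0=\Pi_{\sqrt r}(2\psi).$$
Otherwise we choose $u=0$.

By (A4), the minimizer for $\F(\int v|\psi)$ is the law of $\eta+Z$, for a drift whose cost equals the entropy relative to $\nu_u$. Put
$$\Phi=\Pi_b(\psi+Z),\qquad\zeta=\Phi-u,\qquad Y=|\Phi|^2-r .$$
Suppose $|\eta|\le b/10$. Then $\min\{\cV(\psi+Z+\eta),gb^6\}\ge\cV(\Phi+\eta)$. Indeed, when the projection acts it lowers $|\psi+Z+\eta|$ within the range where $\cV$ increases, and $\cV(\Phi+\eta)\lesssim gb^4$. The event $|\eta|>b/10$ contributes $O(a^\infty)$. Distinguishing $Y\le1$ from $Y>1$, we see that the second term of $v$ is at least $-Ca^2(1+|\eta|^{14}+b^{28}Y^2)$.

We combine this with \eqref{entropy}, \eqref{expand} and $\int_0^1\|\cL(\dot Z_t)\|^2dt\ge\|\cL(Z)\|^2$. The result is
\begin{equation}\label{start}
\frac{\F(\int v|\psi)}{|\Lambda|}\ge\frac{\Tr q(g\sM)}{2|\Lambda|}-grc_\kappa+\cE+\frac g3\av{Y^2}+g\sum_n\av{T_n}-Cg^2 .
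\end{equation}

To estimate the $T_n$, write $\delta_0=j_\kappa+{\rm div}\,\mathbf J$, where $\mathbf J$ is radial, supported in $|x|\le1/\kappa$, and $|\mathbf J(x)|\lesssim|x|^{-2}$. Then
\begin{equation}\label{parts}
\av{Ff}=\av{(j_\kappa*F)f}-\av{(\mathbf J*F)\cdot\nabla f}.
\end{equation}
By hypercontractivity, a polynomial of degree at most three in $\eta$ exceeds $b$ times its $L^2$ norm with probability $O(a^\infty)$. In the estimates below we bound such polynomials by this value. The exceptional events are handled by the Schwarz inequality and are negligible.

\subsection{The case $r>\kappa^2/g$}
Put
$$\cB=\av{|\nabla\psi|^2}+\cE+g\av{Y^2}+g^2 .$$
We write $A\approx A'$ if $|A-A'|\lesssim g^{1/50}\cB+g^{3/2}\av{Y^2}^{1/2}+g^2$.

\medskip\noindent{\it Bounds on $\zeta$.} Let $\psi_b=\Pi_b\psi$ and $Y_u=r-|u|^2\ge0$. We have $(|\Phi|-\sqrt r)^2\le Y^2/r\le g\kappa^{-2}Y^2$ and $|\Phi-\psi_b|\le|Z|$. With \eqref{Zb},
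\begin{equation}\label{amp}
\av{(|\Phi|-\sqrt r)^2}+\av{(|\psi_b|-\sqrt r)^2}\lesssim\kappa^{-2}\cB .
\end{equation}
Pointwise, $|u_0-\psi_b|^2$ and $r-|u_0|^2$ are at most $4(|\psi_b|-\sqrt r)^2$. The averages of $|u-u_0|^2$ and of $j_\kappa*|u_0|^2-|u|^2$ are $O(\kappa^{-2}\av{|\nabla\psi|^2})$. Therefore
\begin{equation}\label{zeta}
\av{|\zeta|^2}+\av{Y_u}+\av{Y^2}\lesssim\kappa^{-2}\cB,\qquad\av{|\nabla\zeta|^2}+\av{|\nabla u|^2}\lesssim\cB .
\end{equation}
Let $Z'=\Phi-\psi_b-Z$. Then $|Z'|\le2|Z|$ and $\av{|\nabla Z'|^2}\lesssim\cB$. Also $Z'=0$ unless $|\Phi|=b$ or $|\psi_b|=b$, and by \eqref{amp} this set has density $O(\kappa^{-2}\cB)$. We have
\begin{equation}\label{split}
\zeta=(\psi_b-u)+Z+Z',\qquad Y=-Y_u+\cL(\zeta)+|\zeta|^2,
\end{equation}
where $\psi_b-u$ and $Y_u$ are deterministic. By the Schwarz inequality, each of the functions $f=|\zeta|^2,\ \zeta^2,\ Y\zeta,\ Z',\ \cL(Z')$ satisfies
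\begin{equation}\label{quad}
\av{|\nabla f|+\kappa|f|}\lesssim b\kappa^{-1}\cB,\qquad\av{|\nabla f|^2+\kappa^2|f|^2}\lesssim b^4\cB .
\end{equation}

\medskip\noindent{\it Bounds on the noise.} Let $F$ be one of the centered fields
$$\cL,\quad\eta_{\rm hi},\quad\cN-\E\cN,\quad\cN_{\rm hi},\quad\eta^2-\E\eta^2,\quad\cL\eta-\E\cL\eta,\quad\eta^{(3)} .$$
Its covariance operator is $O(\xi^2)$. For the first two fields this is immediate. For the others it follows from $\int D^2\lesssim1/\kappa$ and $g\|D\|\lesssim g\kappa^{-2}$. By Lemma \ref{Bog}(b) and \eqref{kernel}, its covariance kernel is $O(\langle x-y\rangle^{-1}+1/\xi)$.

The operator bound gives $\Var(j_\kappa*F)\lesssim\xi^2\kappa^3\le\xi\kappa^2$. For $\mathbf J*F$ we use the kernel bound on the part of $\mathbf J$ in $|x|\le\xi$, and the operator bound on the rest. This gives $\Var(\mathbf J*F)\lesssim\xi$. By \eqref{parts} and \eqref{quad},
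\begin{equation}\label{noise}
g\,|\av{Ff}|\lesssim b^2g^{3/4}\kappa^{-1}\cB=b^2g^{7/100}\cB\approx0,
\end{equation}
and the same holds with $\bar f$ in place of $f$.

\medskip\noindent{\it The terms $T_1,T_2,T_3,T_5,T_6$.} A deterministic function times a centered field has mean zero. Thus \eqref{split} and \eqref{noise} give $g\av{T_1}\approx0$.

In $T_2$, the part with $\eta_{\rm hi}$ is covered by \eqref{noise}. Since $\E|\eta_{\rm lo}|^2\lesssim g^{1/2}$, the other part contributes at most $Cbg^{5/4}\av{|Y\zeta|}\lesssim bg^{3/4}\kappa^{-1}\cB$. So $g\av{T_2}\approx0$.

We have $\E(\cN-\cN_{\rm hi})^2\lesssim g$. Hence $g\av{T_3}\approx g\av{Y\cN_{\rm hi}}\approx2g\re\av{\bar Zu\cN_{\rm hi}}$.

In $T_5$ the means of $\cN$ and $\eta^2$ are $O(g^{1/2})$. They contribute $O(g^{3/2}\kappa^{-2}\cB)=O(g^{7/50}\cB)$. So $g\av{T_5}\approx0$.

Finally $\E\eta^{(4)}=2(\E\cN)^2+|\E\eta^2|^2=O(g)$, and so $g\av{T_6}\approx2g\re\av{\bar Z\eta^{(3)}}$.

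\medskip\noindent{\it The term $T_4$.} Its centered part is $\approx2g\re\av{\bar Z(\cL\eta-\E\cL\eta)}$. It remains to treat the mean $\alpha=\E\cL\eta-ud$. By Lemma \ref{Bog}(b), $|\alpha|\lesssim\sqrt{rg}$. Write $\bar u\alpha=\alpha_1+i\alpha_2$. Since $\alpha=u\bar u\alpha/r+\alpha Y_u/r$ and $Y_u\le r$,
\begin{equation}\label{meanforce}
2\re\bar\zeta\alpha=\frac{\alpha_1}r\big(Y+Y_u-|\zeta|^2\big)+O\big(g^{1/2}|\zeta|Y_u^{1/2}\big)+O\big(|\zeta||\alpha_2|/\sqrt r\big).
\end{equation}
Here $|\alpha_1|/r\lesssim g^{1/2}$. By \eqref{zeta}, the first two terms contribute $\approx0$.

The transverse part $\alpha_2(x)$ is the covariance of $\cL(x)$ with $\im(\bar u\eta)(x)$. Under $\nu_D$, the covariance of $\cL(y)$ with this variable is
$$k_x(y)=\im\big(\bar u(x)u(y)\big)D(x-y),$$
which vanishes at $y=x$. Under $\nu_u$ it is $(1-g\sM_u)k_x$. Hence $\alpha_2(x)=-g\langle\sM_u\delta_x,k_x\rangle$. Now $|k_x(y)|\le\sqrt r\,|u(y)-u(x)||D(x-y)|$ and $\int|y|^2D(y)^2dy\lesssim\kappa^{-3}$. By Lemma \ref{Bog}(c),
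$$\av{\alpha_2^2/r}\lesssim g^2\xi\kappa^{-3}\av{|\nabla u|^2}.$$
The last term in \eqref{meanforce} therefore contributes $O(g^{7/4}\kappa^{-5/2}\cB)=O(g^{1/20}\cB)$.

\medskip\noindent{\it Conclusion.} We have shown
$$g\sum_n\av{T_n}\approx2\re\av{\bar Z(F^\bullet+g\eta^{(3)})}.$$
The errors in $\approx$ are at most $\varepsilon\cE+\frac g3\av{Y^2}+\frac12\av{|\nabla\psi|^2}+Cg^2$, with $\varepsilon=Cg^{1/50}$.

Let $F_t$ be the conditional expectation of $F^\bullet+g\eta^{(3)}$ at time $t$. Since the drift is adapted, the linear term equals $2\re\int_0^1\av{\overline{\dot Z_t}F_t}dt$. The field $F^\bullet$ lies in the second Wiener chaos, so conditioning multiplies its covariance by $t^2$. Its conditional expectation is orthogonal to that of $\eta^{(3)}$, by parity. Completing the square gives
$$
(1-\varepsilon)\cE+2\re\int_0^1\av{\overline{\dot Z_t}F_t}dt\ge-\frac{\frac13\av{\bar F^\bullet DF^\bullet}+g^2\av{\bar\eta^{(3)}D\eta^{(3)}}}{1-\varepsilon}.
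$$
Insert this in \eqref{start}. Then Lemma \ref{Bog}(a), (e) and \eqref{LYterm} give \eqref{goal}.

\subsection{The case $r\le\kappa^2/g$}
Now $u=0$, $\sM=0$, $\eta\sim\nu_D$ and $\zeta=\Phi$. Thus
$$\sum_n\av{T_n}=\av{2Y\re\bar\Phi\eta}+\av{2|\Phi|^2\cN+\re\bar\Phi^2\eta^2}+\av{2\re\bar\Phi\eta^{(3)}}.$$
By \eqref{kernel}, the standard deviations of $(j_\kappa*F,\mathbf J*F)$ are at most a constant times
$$(\kappa^{1/2},\kappa^{-1/2})\ \text{ for }\eta,\qquad(\kappa,\sqrt\ell)\ \text{ for }\cN,\ \eta^2,\qquad(\kappa^{3/2}\sqrt\ell,1)\ \text{ for }\eta^{(3)} .$$
We apply \eqref{parts}, with the Schwarz inequality for the last term. Put $Y_*=\kappa^2/g+|Y|\ge|\Phi|^2$. Then $g|\sum\av{T_n}|$ is at most a constant times
\begin{multline*}
gb\av{\kappa^{1/2}|Y|Y_*^{1/2}+\kappa^{-1/2}Y_*|\nabla\Phi|+\kappa Y_*+\sqrt\ell\,Y_*^{1/2}|\nabla\Phi|}\\
+g\kappa^{3/2}\sqrt\ell\,\av{Y_*}^{1/2}+g\av{|\nabla\Phi|^2}^{1/2}.
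\end{multline*}
By Young's inequality and $b^C\kappa^3\le g^2$, we get
$$g\Big|\sum\av{T_n}\Big|\le\tfrac14\av{|\nabla\Phi|^2}+\tfrac g3\av{Y^2}+Cg^2 .$$
Since $\av{|\nabla\Phi|^2}\le2\av{|\nabla\psi|^2}+2\cE$, \eqref{start} again gives \eqref{goal}. \qed

\section{Proof of Lemma \ref{L4}}\label{secL4}
If $r\le\kappa^2/g$, we translate $\nu_0$ by the square root of the original parameter $r$. The mean of $\cV$ is then zero. The entropy is $O(a^2|\Lambda|)$, because $m=a$ whenever the translation is not zero.

Let $r>\kappa^2/g$ and $u=\sqrt r$. Let $F_t^\circ$ be the conditional expectation of $F^\circ$ at time $t$. We take for $\nu$ the law of
$$
\phi=(\sqrt r+g^5\psi)+\eta+Z,\qquad\dot Z_t=-\gamma_{1/\xi}F_t^\circ,
$$
where $\psi$ is independent of $(\eta_t)$ and has covariance $\gamma-D$. The field $\dot Z_t$ lies in the second chaos, and
$$\E|\dot Z_t(x)|^2\lesssim g^2\int_{|k|\ge1/\xi}|k|^{-5}dk\lesssim g .$$
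So $Z(x)$ is $O(g^{1/2})$ in every $L^n$, and $\nu$ satisfies the moment assumption.

The entropy $S(\nu\|\nu_0)$ is at most the sum of the entropies of the two independent parts. For $\sqrt r+g^5\psi$ it is $O(a^2+\kappa^3\ell)|\Lambda|$. The term $g^5\psi$ changes the mean of $\cV$ by $O(g^6)$. For $\eta+Z$ we use (A4), \eqref{entropy} and \eqref{expand}, with $\zeta=Z$ and $Y=\cL(Z)+|Z|^2$. The quantities $g\av{Y^2}$, $g\av{\cL(Z)^2}$ and $g\av{\cL(\dot Z_t)^2}$ are $O(g^2)$. Hence
$$
\frac{S(\nu\|\nu_0)+\E_\nu\int\cV}{|\Lambda|}\le\frac{\Tr q(2grD)}{2|\Lambda|}-grc_\kappa+\cE+g\sum_n\av{T_n}+Cg^2 .
$$

The terms $T_1$, $T_2$ and the first part of $T_6$ are odd in the Brownian motion, so their means vanish. The means of $T_5$, $|Z|^2\cN$ and $\eta^{(4)}$ are $O(g)$. Since $\E Z=0$,
$$g\sum_n\av{T_n}=2\re\av{\bar ZF^\circ}+O(g^2)=-\tfrac23\av{\bar F^\circ\gamma_{1/\xi}F^\circ}+O(g^2).$$
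Since $\gamma_{1/\xi}\le D$, we have $\cE\le\frac13\av{\bar F^\circ\gamma_{1/\xi}F^\circ}$. Lemma \ref{Bog}(d) and \eqref{LYterm} complete the proof. \qed

\section{Appendix}
A graph on the index set of a family of random variables is a \emph{dependency graph} if any two disjoint subfamilies with no edge between them are independent. In (A1) and (A2), $(A_e)$ is a finite family of events with a dependency graph $\sim$. We put $\pi_e=P(A_e)$ and $\delta_e=\pi_e+\sum_{e'\sim e}\pi_{e'}$, and we let $P_0$ be the probability that no $A_e$ occurs.

\medskip\noindent{\bf(A1)} Suen's inequality, in the form of Janson \cite{Jan}:
$$\ln P_0\le-\sum_e\pi_e+e^{2\max\delta_e}\sum_{e\sim e'}P(A_e\cap A_{e'}).$$

\noindent{\bf(A2)} The Lov\'asz local lemma \cite{AS}: if $x_e\in[0,1)$ and $\pi_e\le x_e\prod_{e'\sim e}(1-x_{e'})$, then $P_0\ge\prod(1-x_e)$. If all $\delta_e\le\frac14$, we can take $x_e=\pi_e/(1-2\delta_e)$ and obtain
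$$-\ln P_0\le\sum_e\pi_e+C\sum_e\pi_e\delta_e .$$

\noindent{\bf(A3)} Consider a sum of $n$ real variables bounded by $A$, with a dependency graph whose degrees are less than $\Delta$. Its $k$-th cumulant is at most $2^{k-1}k^{k-2}n\Delta^{k-1}A^k$ in modulus \cite[Chapter 9]{FMN}.

We call $\Sigma$ a \emph{local sum} if it has one term for each unit cube of $\Lambda$, the terms are $O(ab^C)$, and families of terms at distance more than $Cb$ are independent. Then $\Delta A\ll1$, the cumulant series converges, and the orders $k\ge3$ add up to $O(a^3b^C|\Lambda|)$. Therefore
$$\F(\Sigma)=\E\Sigma-\tfrac12\Var\,\Sigma+O(a^2|\Lambda|).$$
Changing each term by $O(a^{3/2})$ in $L^2$, within the class of local sums, changes the variance by $O(a^2|\Lambda|)$. Sums over regular steps or pairs are made local by assigning each summand to the cube of one of its points $y_i$.

\medskip\noindent{\bf(A4)} F\"ollmer's formula for the entropy \cite{Leh} (see \cite{BD} for Brownian motions in a Hilbert space). Let $\eta_t$ be a Brownian motion whose law at time one is the Gaussian measure $\nu$. Let $\mathcal Q(z)$ be the entropy, relative to $\nu$, of the translate of $\nu$ by $z$. For an adapted drift with $Z_0=0$, the law $\nu'$ of $\eta_1+Z_1$ satisfies
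$$S(\nu'\|\nu)\le\E\int_0^1\mathcal Q(\dot Z_t)\,dt .$$
Every $\nu'$ of finite entropy arises in this way with equality, on a suitable filtered probability space. In that case $\E\mathcal Q(Z_1)\le S(\nu'\|\nu)$, which is Talagrand's transport inequality.

\begin{thebibliography}{99}
\bibitem{AS} N. Alon, J. Spencer, {\it The Probabilistic Method}, Wiley, Chapter 5.
\bibitem{AMT} P. Arnold, G. Moore, B. Tom\'a\v sik, $T_c$ for homogeneous dilute Bose gases: a second-order result, arXiv:cond-mat/0107124.
\bibitem{BG} N. Barashkov, M. Gubinelli, A variational method for $\Phi^4_3$, Duke Math. J. 169 (2020).
\bibitem{BBCD} G. Basti, C. Boccato, S. Cenatiempo, A. Deuchert, A new upper bound on the specific free energy of dilute Bose gases, preprint (2025).
\bibitem{BBCOS} G. Basti, M. Brooks, S. Cenatiempo, A. Olgiati, B. Schlein, The Lee-Huang-Yang energy for a dilute gas of hard spheres: an upper bound, arXiv:2603.13084.
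\bibitem{BBHLV} G. Baym, J.-P. Blaizot, M. Holzmann, F. Lalo\"e, D. Vautherin, The transition temperature of the dilute interacting Bose gas, Phys. Rev. Lett. 83 (1999).
\bibitem{BU} V. Betz, D. Ueltschi, Critical temperature of dilute Bose gases, Phys. Rev. A 81 (2010).
\bibitem{BOS} M. Brooks, J. Oldenburg, D. Saint Aubin, Upper bound for the free energy of the dilute Bose gas around the critical temperature, arXiv:2612.40757.
\bibitem{BOSS} M. Brooks, J. Oldenburg, D. Saint Aubin, B. Schlein, Third order upper bound for the ground state energy of the dilute Bose gas, preprint.
\bibitem{BD} A. Budhiraja, P. Dupuis, A variational representation for positive functionals of infinite dimensional Brownian motion, Probab. Math. Statist. 20 (2000).
\bibitem{D} F. J. Dyson, Ground-state energy of a hard-sphere gas, Phys. Rev. 106 (1957).
\bibitem{FMN} V. F\'eray, P.-L. M\'eliot, A. Nikeghbali, {\it Mod-$\phi$ Convergence: Normality Zones and Precise Deviations}, Springer (2016); arXiv:1304.2934.
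\bibitem{F6} S. Fournais, L. Junge, T. Girardot, L. Morin, M. Olivieri, A. Triay, The free energy of dilute Bose gases at low temperatures interacting via strong potentials, arXiv:2408.14222.
\bibitem{FS} S. Fournais, J. P. Solovej, The energy of dilute Bose gases, Ann. of Math. 192 (2020); II, Invent. Math. 232 (2023).
\bibitem{FKSS} J. Fr\"ohlich, A. Knowles, B. Schlein, V. Sohinger, The mean-field limit of quantum Bose gases at positive temperature, J. Amer. Math. Soc. 35 (2022).
\bibitem{Gin} J. Ginibre, Some applications of functional integration in statistical mechanics, in {\it Statistical Mechanics and Quantum Field Theory} (Les Houches 1970), Gordon and Breach (1971).
\bibitem{HHNST} F. Haberberger, C. Hainzl, P. T. Nam, R. Seiringer, A. Triay, The free energy of dilute Bose gases at low temperatures, arXiv:2304.02405.
\bibitem{HHST} F. Haberberger, C. Hainzl, B. Schlein, A. Triay, Upper bound for the free energy of dilute Bose gases at low temperature, arXiv:2405.03378.
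\bibitem{Jan} S. Janson, New versions of Suen's correlation inequality, Random Structures Algorithms 13 (1998).
\bibitem{LeeYang} T. D. Lee, C. N. Yang, Low-temperature behavior of a dilute Bose system of hard spheres. I, Phys. Rev. 112 (1958).
\bibitem{Leh} J. Lehec, Representation formula for the entropy and functional inequalities, Ann. Inst. H. Poincar\'e Probab. Stat. 49 (2013).
\bibitem{LNR} M. Lewin, P. T. Nam, N. Rougerie, Classical field theory limit of many-body quantum Gibbs states in 2D and 3D, Invent. Math. 224 (2021).
\bibitem{LY} E. H. Lieb, J. Yngvason, Ground state energy of the low density Bose gas, Phys. Rev. Lett. 80 (1998).
\bibitem{Mac} O. Macchi, The coincidence approach to stochastic point processes, Adv. Appl. Probab. 7 (1975).
\bibitem{NZZ} P. T. Nam, R. Zhu, X. Zhu, $\Phi^4_3$ theory from many-body quantum Gibbs states, preprint (2025).
\bibitem{OAI} OpenAI, Bose--Einstein condensation at positive temperature in the dilute hard-sphere gas, preprint (October 2026).
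\bibitem{Rob} D. W. Robinson, {\it The Thermodynamic Pressure in Quantum Statistical Mechanics}, Springer (1971).
\bibitem{Rue} D. Ruelle, {\it Statistical Mechanics: Rigorous Results}, World Scientific (1999).
\bibitem{S} R. Seiringer, Free energy of a dilute Bose gas: lower bound, Commun. Math. Phys. 279 (2008), 595--636.
\bibitem{Wu} T. T. Wu, Ground state of a Bose system of hard spheres, Phys. Rev. 115 (1959), 1390--1404.
\bibitem{YY} H.-T. Yau, J. Yin, The second order upper bound for the ground energy of a Bose gas, J. Stat. Phys. 136 (2009), 453--503.
\bibitem{Y} J. Yin, Free energies of dilute Bose gases: upper bound, J. Stat. Phys. 141 (2010), 683--726.
\end{thebibliography}
\end{document}
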